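# Global approximate controllability of the Ladyzhenskaya–Smagorinsky equations with no-slip walls by a localized force independent of the initial state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve J.-L. Lions' approximate controllability problem for shear-thickening incompressible fluids, among them the Ladyzhenskaya and Smagorinsky models. The viscous stress grows like $|Dy|^{p-2}Dy$ with any $p>2$, and may be degenerate at rest. The fluid fills an arbitrary bounded connected open set in dimension $d\ge2$ and obeys the no-slip condition. We show that a smooth force, supported in any prescribed open subset, brings the velocity arbitrarily close to any finite-energy target at any prescribed time. One and the same force does so for all initial states, all weak solutions with the energy inequality, and all disturbances of a given size. The known results for these fluids are local, and the recent global results for the Navier–Stokes equations rest on convection. Here the control acts at a distance through the nonlinear viscous stress of high-order multipole flows. These flows are exponentially small at the wall, so no boundary layer has to be analyzed.

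## 1. Introduction

### 1.1 Controlled dynamic equations of a shear-thickening fluid

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be bounded, open and connected. No regularity of $\partial\Omega$ is assumed. Let $\omega\subset\Omega$ be open and nonempty. We consider

$$
\begin{aligned}
y_t-\operatorname{div}S(Dy)+(y\cdot\nabla)y+\nabla\pi&=f+u &&\text{in }(0,T)\times\Omega,\\
\operatorname{div}y&=0&&\text{in }(0,T)\times\Omega,\\
y&=0&&\text{on }(0,T)\times\partial\Omega,\\
y(0)&=y_0&&\text{in }\Omega .
\end{aligned}\tag{1.1}
$$

Here $Dy$ is the symmetric part of $\nabla y$, $f$ is a disturbance, and the control $u$ is supported in $\omega$. For a symmetric matrix $X$, put $S_p(X)=|X|^{p-2}X$.

**Assumption (S).** Let $p>2$. The map $S$ is a $C^1$ map of the symmetric matrices into themselves, with $S(0)=0$. There are $c_0,C_0,\nu_1>0$ and $0<\gamma\le\min\{1,p-2\}$ such that

$$
(S(X)-S(Z)):(X-Z)\ge c_0(|X|+|Z|)^{p-2}|X-Z|^2,\tag{1.2}
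$$

$$
|S'(X)-\nu_1S_p'(X)|\le C_0(1+|X|)^{p-2-\gamma}.\tag{1.3}
$$

The main example is Ladyzhenskaya's law [Lad]

$$
S(X)=\nu_0X+\nu_1|X|^{p-2}X,\qquad \nu_0\ge0,\quad\nu_1>0.\tag{1.4}
$$

For $p=3$ this is Smagorinsky's turbulence model [Sm]. The Carreau–Yasuda laws $S(X)=\nu_0X+\nu_1(k+|X|^b)^{(p-2)/b}X$, with $k,b>0$, also satisfy (S).

**Notation.** We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product, and $B_r$ for the ball $B(0,r)$. The space of divergence-free fields in $C_c^\infty(\Omega)$ is $\mathcal V$. Its closures in $L^2$ and $W^{1,p}$ are $H$ and $W_p$. The orthogonal projection of $L^2(\Omega)$ onto $H$ is $P$. The norm of $H^{-1}(\Omega)$ dual to $\|\nabla\cdot\|$ is $\|\cdot\|_{-1}$. Fields are extended by zero when needed.

### 1.2 Weak solutions

**Definition 1.1.** Let $f\in L^2(0,T;H^{-1}(\Omega))$. A weak solution of (1.1) is a field $y\in C_w([0,T];H)\cap L^p(0,T;W_p)$ with $y(0)=y_0$ that has two properties. First, for every $z\in\mathcal V$,

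$$
\frac{d}{dt}(y,z)+(S(Dy),Dz)-((y\cdot\nabla)z,y)=\langle f+u,z\rangle\quad\text{in }\mathcal D'(0,T).\tag{1.5}
$$

Second, for almost every $s$ and every $t\in[s,T]$,

$$
\tfrac12\|y(t)\|^2+\int_s^t(S(Dy),Dy)\le\tfrac12\|y(s)\|^2+\int_s^t\langle f+u,y\rangle.\tag{1.6}
$$

For $p\ge(3d+2)/(d+2)$, existence is classical and (1.6) is an equality [Lad], [Li.1]. Existence for all $p>2d/(d+2)$ in bounded domains is proved in [D-R-W], and (1.6) passes to the limit from the approximating problems. Our proofs use only (1.5) and (1.6). In particular they need neither uniqueness nor regularity.

### 1.3 The controllability problem

Lions conjectured that the velocities of a viscous fluid attainable by a localized force are dense in the energy space; see [Li.2]. For the Navier–Stokes equations with no-slip walls, this has recently been proved [H-L-Z], [L-L-W-Z].

The same question for (1.1) concerns both shear-thickening materials and the basic model of large eddy simulation. To our knowledge it has remained open for every $p>2$. The controllability of power-law and Carreau–Yasuda flows is raised as an open question in [C-L, Section 5].

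Three features of the Newtonian problem are lost here.

1. Potential flows no longer solve the equation, because $\operatorname{div}S(\nabla^2\theta)$ is in general not a gradient when $\theta$ is harmonic.
2. For $p\ge3$, large and fast motions are not governed by the Euler equations.
3. When $S'(0)=0$, the linearization at rest has no viscosity, so there is no local parabolic controllability theory to rely on.

### 1.4 Main result

**Main Theorem A.** *Assume (S), and let $T,M,\varepsilon>0$. Call $y$ an admissible response to $u$ if it is a weak solution of (1.1) for some $y_0\in H$ and some $f$ with $\|f\|_{L^2(0,T;H^{-1})}\le M$.*

*(a) (Approximate controllability.) For every $y_1\in H$ there is $u\in C_c^\infty((0,T)\times\omega)$ such that every admissible response satisfies*

$$
\|y(T)-y_1\|\le\varepsilon .
$$

*(b) (Tracking.) For every $\bar y\in C([0,T];H)$ there are $u\in C_c^\infty((0,T)\times\omega)$ and a finite union of intervals $I\subset[0,T]$, with $T\in I$ and $|I|\ge T-\varepsilon$, such that every admissible response satisfies*

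$$
\|y(t)-\bar y(t)\|\le\varepsilon\qquad\text{for all }t\in I .
$$

No bound is imposed on $y_0$, and $u$ does not depend on $y_0$.

**Remark 1.1 (Yield stress).** The control depends on $f$ only through $M$. A uniformly bounded additional stress may therefore be put into $f$, even if it depends on $y$. This covers Herschel–Bulkley fluids with $p>2$.

**Remark 1.2 (Boundary control).** Let $\Omega$ be Lipschitz, and let $\Gamma_0\subset\partial\Omega$ be relatively open and nonempty. Take a ball $B$ centered on $\Gamma_0$ with $\overline B\cap\partial\Omega\subset\Gamma_0$. Apply Theorem A in $\Omega\cup B$, with $\omega=B\setminus\overline\Omega$ and $f=0$. Restriction to $\Omega$ gives approximate controllability by a Dirichlet control on $\Gamma_0$. This control is the trace of the solution, so it does depend on $y_0$.

**Remark 1.3 (Scope).** We make no claim about exact controllability, the size of $u$, or the range $p\le2$.

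### 1.5 Orientation

A force in $\omega$ can switch a flow $A\beta$ on or off almost instantly, provided $\beta$ is a gradient outside $\omega$. Suppose $A$ is large and the flow is left on for a time of order $A^{1-p}$. Since $p>2$, the particles hardly move. The viscous stress nevertheless adds to the velocity a multiple of

$$
F(\beta)=\operatorname{div}S_p(D\beta),\tag{1.7}
$$

modulo a gradient. This creates vorticity outside $\omega$, so the first obstruction of Section 1.3 becomes the control mechanism.

The difficulty is that a potential flow slips at the wall. We use multipoles of degree about $n$, which are exponentially small at the wall, and cut them off. The error is measured in $L^2$, a norm that does not see the no-slip condition.

All losses in the argument are of size $e^{Cn}$, with $C$ independent of the distance to the wall. In a ball that is small relative to this distance, the decay of the multipoles outweighs the losses. Thus the region where we can act grows by a fixed factor, and repetition covers $\Omega$.

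Sections 2–4 carry this out for smooth approximate trajectories. Section 5 shows that all weak solutions follow a suitably chosen one.

### 1.6 Comparison with the literature

**Newtonian fluids.** Coron, Marbach and Sueur [C-M-S] proved global controllability under Navier conditions. The no-slip problem in smooth domains of dimension two and three was solved by Huang, Liu and Zhuo [H-L-Z] and by Liao, Lü, Wang and Zhang [L-L-W-Z]. Both papers transport the fluid through the control region and analyze oscillating boundary layers. They also obtain exact controllability to trajectories. Their controls depend on the initial state.

**Nonlinear viscosity.** The closest earlier result is the local null controllability theorem of de Carvalho, Límaco, Menezes and Thamsten [C-L-M-T], for a class of power-law fluids. See [B-L] for a Ladyzhenskaya–Boussinesq system. When the viscosity depends on a spatial integral of the velocity gradient, local results are in [F-L-M] and [G-T]. All of these require data close to the target. For second grade fluids, approximate controllability by forces that are not localized is studied in [N-R].

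**Origin of the tools.** The use of large potential flows goes back to Coron's return method [Co]. Enlarging the set of available forces by short, large pulses is the saturation method of Agrachev and Sarychev [A-S]; see also [Sh] and [G-H-M].

A separation argument with harmonic fields that are exponentially small at the wall appears in [H-L-Z, Section 4], for the quadratic Stokes drift. Our Sections 3 and 4 apply separation to the viscous stress (1.7) instead.

We also use Maurey's sampling lemma [Pi], the moment argument from Helgason's support theorem [Hel], and the relative energy method, for which see [A-F].

### 1.7 Beginning of the proof of Theorem A: reduction to a smooth constant target

**Main Theorem B.** *Statement (b) of Theorem A holds when $\bar y(t)\equiv a\in\mathcal V$.*

Theorem B implies Theorem A. Given $\bar y$, choose $0=t_0<\dots<t_K=T$ and $a_j\in\mathcal V$ with $\|\bar y(t)-a_j\|\le\varepsilon/2$ on $[t_{j-1},t_j]$. A weak solution restricts to a weak solution on each of these intervals. Apply Theorem B on each of them with tolerance $\varepsilon/(2K)$, and join the controls. This gives (b), and (a) is a special case.

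## 2. Approximate trajectories, their cost, and the subspace $G$ of increments of zero cost

For $a\in\mathcal V$, put

$$
\mathcal N(a)=P\big(\operatorname{div}S(Da)-(a\cdot\nabla)a\big)\in H.
$$

This map is continuous on finite-dimensional subspaces of $\mathcal V$.

**Definition 2.1.** A *path* is a continuous, piecewise affine map $V:[t_0,t_1]\to\mathcal V$, together with a control $u\in L^1(t_0,t_1;L^2(\omega))$. Its *residual* and *cost* are

$$
\mathcal R=V'-\mathcal N(V)-Pu,\qquad \int_{t_0}^{t_1}\big(1+\|\nabla V\|_\infty+\|\mathcal R\|\big)\,dt.\tag{2.1}
$$

For $a,b\in\mathcal V$, let $\rho(a,b)$ be the infimum of the costs of paths from $a$ to $b$.

Concatenation gives $\rho(a,c)\le\rho(a,b)+\rho(b,c)$. For $w\in L^2(\omega)$, traverse the segment from $a$ to $b$ in time $\tau$ with $u=w/\tau$, and let $\tau\to0$. This gives

$$
\rho(a,b)\le\|b-a-Pw\|.\tag{2.2}
$$

In particular, $|\rho(a,b)-\rho(a',b')|\le\|a-a'\|+\|b-b'\|$. So $\rho$ extends continuously to $H\times H$, and the triangle inequality and (2.2) persist. Define

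$$
G=\{v\in H:\ \rho(a,a+sv)=0\ \text{ for all }a\in H,\ s\in\mathbb R\}.
$$

This is a closed linear subspace of $H$ that contains $PL^2(\omega)$. Let $G^\perp$ be its orthogonal complement in $H$. For $v\in L^2(\Omega)$, define the seminorm

$$
[v]=\operatorname{dist}(Pv,G)=\sup\{(m,v):\ m\in G^\perp,\ \|m\|\le1\}.\tag{2.3}
$$

The triangle inequality and (2.2) give

$$
\rho(a,b)\le[b-a].\tag{2.4}
$$

The goal of Sections 2–4 is the following result.

**Theorem 2.2.** *$G=H$. Thus any two elements of $\mathcal V$ are joined by paths of arbitrarily small cost.*

We first show that residuals may be measured modulo $G$.

**Lemma 2.3.** *Let $a,z\in\mathcal V$, $\tau>0$ and $a_s=a+sz$. Then*

$$
\rho(a,a+z)\le\sup_{0\le s\le1}\Big\{\tau\big(1+\|\nabla a_s\|_\infty\big)+[z-\tau\mathcal N(a_s)]\Big\}.
$$

*Proof.* Fix $s$ and $z'\in\mathcal V$. The path $t\mapsto a_s+tz'/\tau$, $0\le t\le h\tau$, with $u=0$, has cost

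$$
h\big\{\tau(1+\|\nabla a_s\|_\infty)+\|z'-\tau\mathcal N(a_s)\|\big\}+o(h).
$$

By (2.4), $\rho(a_s+hz',a_{s+h})\le h[z-z']$. Add these bounds, divide by $h$ and let $h\downarrow0$. Then let $z'\to\tau\mathcal N(a_s)$ in $H$. We find that the upper right derivative of the Lipschitz function $s\mapsto\rho(a,a_s)$ is at most the expression in the statement. Integration in $s$ finishes the proof. ∎

## 3. Short pulses and a criterion for membership in $G$

The map $S_p'$ is homogeneous of degree $p-2$ and smooth away from zero. Treating the cases $|Z|\le|X|/2$ and $|Z|>|X|/2$ separately gives

$$
|S_p'(X+Z)-S_p'(X)|\le C(|X|+|Z|)^{p-2-\gamma}|Z|^\gamma.\tag{3.1}
$$

**Lemma 3.1.** *Let $A,L\ge1$ and $0<\lambda\le1$. Let $a,z,\beta\in\mathcal V$ have $C^2$ norms at most $L$. Then*

$$
\rho(a,a+z)\le[z-\lambda F(\beta)]+CL^pA^{-\gamma}+CA\big([\beta]+[(\beta\cdot\nabla)\beta]\big),\tag{3.2}
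$$

*where $C$ depends only on $S$ and $\Omega$.*

*Proof.* By (2.4),

$$
\rho(a,a+z)\le2A[\beta]+\rho(a+A\beta,\ a+A\beta+z).
$$

Apply Lemma 2.3 to the last term with $\tau=\lambda\nu_1^{-1}A^{1-p}$. The states that occur are $c=A\beta+b$, with $\|b\|_{C^2}\le2L$. They satisfy

$$
\tau(1+\|\nabla c\|_\infty)\le CLA^{2-p},\qquad 
\tau[(c\cdot\nabla)c]\le CA^{3-p}[(\beta\cdot\nabla)\beta]+CL^2A^{2-p}.
$$

By (1.3) and (3.1),

$$
|S'(Dc)-\nu_1A^{p-2}S_p'(D\beta)|\le CA^{p-2-\gamma}L^{p-2}.
$$

Since $\partial_jS(Dc)=S'(Dc)(A\,\partial_jD\beta+\partial_jDb)$ and $\gamma\le1$, it follows that

$$
\|\tau\operatorname{div}S(Dc)-\lambda F(\beta)\|_\infty\le CL^{p-1}A^{-\gamma}.
$$

Finally, $A^{2-p}\le A^{-\gamma}$ and $A^{3-p}\le A$. These estimates give (3.2). ∎

Set

$$
\kappa=2p+1+(3p+1)/\gamma .
$$

**Proposition 3.2.** *Let $L_n\to\infty$, and let $\mathcal B_n=-\mathcal B_n$ be nonempty subsets of $\mathcal V$. Suppose that, uniformly for $\beta\in\mathcal B_n$:*

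*(i) $\|\beta\|_{C^2}=O(L_n)$;*

*(ii) $[\beta]+[(\beta\cdot\nabla)\beta]=O(L_n^{-\kappa})$;*

*(iii) there is $z_\beta\in\mathcal V$ with $\|z_\beta\|_{C^2}=O(L_n)$ and $[z_\beta-F(\beta)]=o(1)$.*

*Let $v\in H$ have the following property:*

*(iv) $(m_n,v)\to0$ whenever $m_n\in G^\perp$, $\|m_n\|\le1$ and $\sup_n\sup_{\beta\in\mathcal B_n}|(m_n,F(\beta))|<\infty$.*

*Then $v\in G$.*

*Proof.* **Step 1: separation.** The set $K_n=G+\operatorname{conv}PF(\mathcal B_n)$ is convex. It is symmetric because $F$ is odd. Let $\delta_n=\operatorname{dist}(v,K_n)$. If $\delta_n>0$, projection onto $\overline{K_n}$ gives a unit vector $m_n\in H$ with

$$
(m_n,v)=\delta_n+\sup_{w\in K_n}(m_n,w).
$$

The supremum lies between $0$ and $\|v\|$. Hence $m_n\in G^\perp$, $|(m_n,F(\beta))|\le\|v\|$ on $\mathcal B_n$, and $\delta_n\le(m_n,v)$. If $\delta_n=0$, take $m_n=0$. By (iv), $\delta_n\to0$.

**Step 2: sampling.** In a Hilbert space, a convex combination of vectors of norm at most $b$ lies within $b/\sqrt k$ of an average of $k$ of them, with repetitions allowed. This is Maurey's lemma. It follows by drawing $k$ vectors independently according to the weights and computing the variance of their mean.

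By (i), $\|F(\beta)\|=O(L_n^{p-1})$. Taking $k=\lceil L_n^{2p}\rceil$, we obtain $\beta_1,\dots,\beta_k\in\mathcal B_n$ with

$$
\Big[v-\frac1k\sum_{j=1}^kF(\beta_j)\Big]=o(1).\tag{3.3}
$$

**Step 3: successive pulses.** Fix $a\in\mathcal V$ and $0<s\le1$, and put $a_j=a+\frac sk\sum_{i\le j}z_{\beta_i}$. All the $a_j$ have $C^2$ norm $O(L_n)$. Apply Lemma 3.1 to each increment, with $\lambda=s/k$ and $A=L_n^{(3p+1)/\gamma}$. The last two terms of (3.2) are then $O(L_n^{-2p-1})$. Summing over $j$,

$$
\rho(a,a_k)\le\max_j\,[z_{\beta_j}-F(\beta_j)]+O(L_n^{-1})=o(1).
$$

By (2.4), (iii) and (3.3), we also have $\rho(a_k,a+sv)=o(1)$. Thus $\rho(a,a+sv)=0$.

The same argument applies to $-v$. Continuity extends the conclusion to all $a\in H$, and the triangle inequality extends it to all real $s$. ∎

**Remark 3.1.** Proposition 3.2 remains true, with the same $\kappa$, after $\Omega$ and $G$ are translated and dilated together. Indeed, a fixed dilation changes the norms and the homogeneous expressions $F(\beta)$ and $(\beta\cdot\nabla)\beta$ only by fixed factors, and $G$ is a linear space.

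## 4. High-order multipoles and unique continuation for $G^\perp$. Proof of Theorem 2.2

Let $U$ be the largest open subset of $\Omega$ on which every $m\in G^\perp$ vanishes almost everywhere. Since $PL^2(\omega)\subset G$, we have $\omega\subset U$.

**Proposition 4.1.** *There is $\Lambda=\Lambda(d,p,\gamma)\ge5$ with the following property. If $B(\bar x,2r)\subset U$ and $B(\bar x,\Lambda r)\subset\Omega$, then $B(\bar x,3r)\subset U$.*

*Proof of Theorem 2.2, given Proposition 4.1.* Suppose $U\ne\Omega$. By connectedness, there is $x_*\in\Omega\cap\partial U$. Take $\bar x\in U$ close to $x_*$, and set $2r=\operatorname{dist}(\bar x,\mathbb R^d\setminus U)\le|\bar x-x_*|$. If $\bar x$ is close enough, then $B(\bar x,\Lambda r)\subset\Omega$. Proposition 4.1 now contradicts the definition of $r$. So $U=\Omega$ and $G^\perp=\{0\}$. ∎

### 4.1 Two multipoles that produce a torque

Let $q$ be harmonic in $\mathbb R^d\setminus\{0\}$ and homogeneous of degree $2-d-k$, with $k\ge1$. Euler's identity gives

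$$
\nabla q=\operatorname{div}\mathbf A(q),\qquad \mathbf A(q)_{ij}=k^{-1}(x_i\partial_jq-x_j\partial_iq),\tag{4.1}
$$

where $(\operatorname{div}\mathbf A)_i=\sum_j\partial_j\mathbf A_{ij}$. The matrix $\mathbf A(q)$ is skew. Hence $\operatorname{div}(\chi\mathbf A(q))$ is divergence-free for every smooth $\chi$ that vanishes near the origin.

Put $\zeta=x_1+ix_2$ and $Jx=(-x_2,x_1,0,\dots,0)$. Define

$$
\Theta_N=\zeta^N|x|^{2-d-2N},\qquad\phi_N=\operatorname{Re}\Theta_N,\qquad\psi_N=\operatorname{Im}\Theta_{2N}.
$$

The function $\Theta_N$ is the Kelvin transform of $\zeta^N$. It is harmonic, and

$$
|\nabla^j\Theta_N(x)|\le C_jN^j|x|^{2-d-N-j}.\tag{4.2}
$$

The tensor

$$
\Sigma_N=S_p'(\nabla^2\phi_N)\,\nabla^2\psi_N
$$

is homogeneous of degree $-pN-(p-1)d$.

**Lemma 4.2.** *For all large $N$,*

$$
t_N:=\int_{|x|=1}x\cdot\Sigma_NJx\,d\sigma\ \ge\ 2^{-N}.
$$

*Proof.* Write $\Theta_N=|x|^{2-d}h^N$ with $h=\zeta/|x|^2$. Let $\xi=\nabla h/h=\nabla\zeta/\zeta-2x/|x|^2$. On the set $\mathcal Z=\{|x|=1,\ |\zeta|\ge1/2\}$ we have

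$$
\xi\cdot\xi=0,\qquad|\xi|^2=2|\zeta|^{-2},\qquad x\cdot\xi=-1,\qquad Jx\cdot\xi=i,
$$

and $\nabla^2\Theta_N=N^2\zeta^N(\xi\otimes\xi+O(1/N))$. Put

$$
\alpha=N\arg\zeta,\qquad X=\operatorname{Re}(e^{i\alpha}\xi\otimes\xi),\qquad Z=\operatorname{Im}(e^{2i\alpha}\xi\otimes\xi).
$$

The identities for $\xi$ give

$$
|X|^2=2|\zeta|^{-4},\qquad X:Z=|X|^2\sin\alpha,\qquad x\cdot XJx=\sin\alpha,\qquad x\cdot ZJx=-\cos2\alpha.
$$

Now $S_p'(X)Z=|X|^{p-2}Z+(p-2)|X|^{p-4}(X:Z)X$. Therefore, on $\mathcal Z$,

$$
x\cdot\Sigma_NJx=4N^{2p-2}|\zeta|^{pN}\Big(|X|^{p-2}\big((p-2)\sin^2\alpha-\cos2\alpha\big)+O(1/N)\Big).
$$

The trigonometric factor has mean $(p-2)/2$ with respect to $\arg\zeta$. The factor $|X|\ge1$ does not depend on $\arg\zeta$. So for large $N$ the integral over $\mathcal Z$ is at least

$$
(p-2)N^{2p-2}\int_{\mathcal Z}|\zeta|^{pN}d\sigma\ge cN^{2p-2}(3/4)^N.
$$

On the unit sphere, $|\nabla^2\Theta_N|\le CN^2|\zeta|^{N-2}$. The complement of $\mathcal Z$ thus contributes $O(N^{2p-2}2^{-pN})$, and the lemma follows. ∎

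### 4.2 Proof of Proposition 4.1

The only fact about the closed subspace $G$ that we use is Proposition 3.2. By Remark 3.1, we may take $\bar x=0$ and $r=1$. Thus $B_2\subset U$ and $B_\Lambda\subset\Omega$.

If $q$ is smooth on $\{|x|>1\}$, then

$$
[v]\le\|v-\nabla q\|_{L^2(\Omega\setminus B_2)}.\tag{4.3}
$$

To see this, cut $q$ off inside $B_2$ so that it becomes smooth on $\mathbb R^d$. Its gradient is then orthogonal to $H$, and (2.3) gives the bound.

Below, $n$ is large. Constants $C$ may depend on $\Lambda$ and $\Omega$, but not on $n$ or on the member of $\mathcal B_n$ under consideration.

**Step 1: the sets $\mathcal B_n$.** Put

$$
\ell=\lceil3^p\rceil,\qquad E_n=7^{\ell n/\gamma},\qquad R_0=2\cdot4^\ell\,7^{\ell/\gamma}.
$$

Take $\chi\in C_c^\infty(\{1/2<|x|<\Lambda-1\})$ with $\chi=1$ for $1\le|x|\le\Lambda-2$. For integers $n\le N\le\ell n$ and $\iota\in\{0,1\}$, set

$$
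\theta_{N,\iota}=E_n\phi_N+\iota\psi_N,\qquad
\beta_{N,\iota}=\operatorname{div}\big(\chi\,(E_n\mathbf A(\phi_N)+\iota\mathbf A(\psi_N))\big).
$$

Then $\beta_{N,\iota}=\nabla\theta_{N,\iota}$ for $1\le|x|\le\Lambda-2$. By (4.2),

$$
|\nabla^j\beta_{N,\iota}(x)|+|\nabla^j\theta_{N,\iota}(x)|\le C(R_0/|x|)^n,\qquad|x|\ge\tfrac12,\quad j\le3.\tag{4.4}
$$

Let $\mathcal B_n\subset\mathcal V$ consist of all the fields

$$
\pm Q\,\beta_{N,\iota}\big(Q^T(x-x_0)\big),\qquad Q\in O(d),\quad|x_0|\le1.
$$

**Step 2: hypotheses (i)–(iii) and the choice of $\Lambda$.** By (4.4), $\|\beta\|_{C^3}\le C(2R_0)^n$ on $\mathcal B_n$. By (3.1) and (4.4),

$$
\|F(\beta)\|_{C^{0,\gamma}}\le C(2R_0)^{(p-1)n},\qquad |F(\beta)|\le C2^{-n}\ \text{ outside }B_{2R_0+1}.
$$

Let $R=2R_0+2$, and require $\Lambda\ge5R$. Multiply $F(\beta)$ by a fixed cutoff that is supported in $B_R$ and equals one on $B_{2R_0+1}$. Apply Lemma A.1 of Appendix A with $L=(2R_0)^{pn}$. This gives (i) and (iii) with

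$$
L_n=(2R_0)^{pk_0n}.
$$

The exponent $k_0=k_0(d,\gamma,R)\ge1$ does not depend on $\Lambda$.

Let $\theta$ be the rotated and translated potential of $\beta\in\mathcal B_n$. Outside $B_2$, we have $\beta=\nabla\theta$ except where $|x-x_0|\ge\Lambda-2$. Use (4.3) with $q=\theta$, and again with $q=|\nabla\theta|^2/2$. By (4.4),

$$
[\beta]+[(\beta\cdot\nabla)\beta]\le C\big(R_0/(\Lambda-2)\big)^n.
$$

So (ii) holds if we fix

$$
\Lambda=5R+R_0(2R_0)^{pk_0\kappa}.
$$

This number depends only on $d,p,\gamma$.

**Step 3: reduction of (iv) to a radial problem.** Fix $\varphi\in C_c^\infty(B_1)$, a radial function $g\in C_c^\infty(B_3)$ and a skew matrix $J_0$. We verify (iv) for

$$
v=\varphi*(gJ_0x)\in\mathcal V.\tag{4.5}
$$

Let $m_n$ be as in (iv), and put $w_n(x)=\int\varphi(x_0)m_n(x+x_0)\,dx_0$. These fields are smooth, vanish on $B_1$, and are bounded in $C^1(\mathbb R^d)$. By Lemma B.1,

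$$
\int_{O(d)}(J_0:QJQ^T)\,Q^Tw_n(Qx)\,dQ=\mu_n(|x|)Jx,\tag{4.6}
$$

where

$$
\mu_n(r)=\frac{2}{(d-1)r^2}\ \operatorname*{mean}_{|x|=r}\ (w_n\cdot J_0x).\tag{4.7}
$$

In particular, $\mu_n=0$ on $(0,1]$ and $|\mu_n'(r)|\le C/r$.

The operator $F$ commutes with translations and orthogonal maps. The pairing of (4.6) with $F(\beta_{N,\iota})$ is therefore an integral, against a fixed finite measure, of numbers $(m_n,F(\beta))$ with $\beta\in\mathcal B_n$. So it is bounded. The symmetric gradient of $\mu_n(|x|)Jx$ is the symmetric part of $\mu_n'(|x|)\,Jx\otimes x/|x|$. Integration by parts thus gives

$$
\Big|\int_{|x|>1}\frac{\mu_n'(|x|)}{|x|}\;x\cdot S_p(\nabla^2\theta_{N,\iota})Jx\,dx\Big|\le C.\tag{4.8}
$$

Here we have replaced $D\beta_{N,\iota}$ by $\nabla^2\theta_{N,\iota}$ on $|x|>\Lambda-2$. By (4.4), this causes only a bounded error.

**Step 4: small moments.** By (3.1), for $E\ge1$,

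$$
\big|E^{2-p}\big(S_p(EX+Z)-S_p(EX)\big)-S_p'(X)Z\big|\le CE^{-\gamma}(|X|+|Z|)^{p-1}.
$$

Subtract the integrals in (4.8) for $\iota=1$ and $\iota=0$, and divide by $E_n^{p-2}$. Using (4.2) and $\gamma\le p-2$, we obtain

$$
\Big|\int_{|x|>1}\frac{\mu_n'(|x|)}{|x|}\;x\cdot\Sigma_NJx\,dx\Big|\le Cn^{2p}E_n^{-\gamma}=Cn^{2p}7^{-\ell n}.
$$

Let $d\lambda_n=\mu_n'(r)\,r^{-(p-2)d}\,dr$ on $[1,\infty)$. These measures have uniformly bounded total variation. By the homogeneity of $\Sigma_N$, the last integral equals $t_N\int r^{-pN}d\lambda_n$. Lemma 4.2 gives

$$
\Big|\int r^{-pN}d\lambda_n\Big|\le Cn^{2p}(2/7)^{\ell n},\qquad n\le N\le\ell n.\tag{4.9}
$$

**Step 5: Bernstein polynomials.** Let $h\in C[0,1]$ vanish on $[0,3^{-p}]$. The polynomials

$$
b_n(s)=\sum_{k=0}^{\ell n}h\Big(\frac k{\ell n}\Big)\binom{\ell n}{k}s^k(1-s)^{\ell n-k}
$$

converge uniformly to $h$. Since $1/\ell\le3^{-p}$, they contain only powers $s^N$ with $n\le N\le\ell n$. The absolute values of their coefficients sum to at most $3^{\ell n}\|h\|_\infty$. By (4.9),

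$$
\Big|\int h(r^{-p})\,d\lambda_n\Big|\le C\|h-b_n\|_\infty+Cn^{2p}(6/7)^{\ell n}\|h\|_\infty\longrightarrow0.
$$

Thus $\int_1^3\mu_n'\,\Phi\,dr\to0$ for every $\Phi\in C[1,3]$ with $\Phi(3)=0$. Since $\mu_n(1)=0$, integration by parts shows that $\int_1^3\mu_n\,\Psi\,dr\to0$ for every $\Psi\in C[1,3]$. By (4.7),

$$
(m_n,v)=\int g\,w_n\cdot J_0x\,dx\longrightarrow0.
$$

This is (iv). By Proposition 3.2, all the fields (4.5) belong to $G$.

**Step 6: conclusion.** Let $m\in G^\perp$. Since $\varphi$ is arbitrary in (4.5), the smooth function

$$
x_0\mapsto\int m(x)\cdot g(x-x_0)J_0(x-x_0)\,dx
$$

vanishes on $B_1$. Differentiating at $x_0=0$ gives $(m,\partial^\alpha(gJ_0x))=0$ for every multi-index $\alpha$. By Lemma B.2, $m$ is curl-free in $B_3$. It is also divergence-free, hence harmonic there. Since it vanishes on $B_2$, it vanishes on $B_3$. ∎

## 5. Relative energy and attraction of all weak solutions. Proof of Theorem B

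For $V\in\mathcal V$ and $e\in W_p$, put

$$
\mathcal D(V,e)=(S(DV+De)-S(DV),De).
$$

By (1.2),

$$
\mathcal D\ge c_0\int_\Omega|De|^p,\qquad \mathcal D\ge c_0\int_\Omega|DV|^{p-2}|De|^2.\tag{5.1}
$$

On $H_0^1(\Omega)$ we have Korn's inequality $\|\nabla e\|^2\le2\|De\|^2$ and Poincaré's inequality. Hence

$$
\|e\|^p+\|\nabla e\|^p\le C\mathcal D.\tag{5.2}
$$

**Lemma 5.1.** *Let $(V,u)$ be a path on $[0,T]$ with residual $\mathcal R$. Let $y$ be a weak solution with control $u$, and put $e=y-V$. For almost every $s$ and every $t\in[s,T]$,*

$$
\tfrac12\|e(t)\|^2+\int_s^t\mathcal D(V,e)\le\tfrac12\|e(s)\|^2+\int_s^t\Big(\langle f,e\rangle-(\mathcal R,e)-((e\cdot\nabla)V,e)\Big).\tag{5.3}
$$

*Proof.* The map $V$ is Lipschitz, with values in a finite-dimensional subspace of $\mathcal V$. By (1.5),

$$
\frac d{dt}(y,V)=(y,V')-(S(Dy),DV)+((y\cdot\nabla)V,y)+\langle f+u,V\rangle.
$$

Subtract the integrated identity from (1.6), and add the identity for $\frac12\|V\|^2$. Then use $((y\cdot\nabla)V,V)=0$ and

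$$
(V',e)=(\mathcal R+u,e)-(S(DV),De)-((V\cdot\nabla)V,e).
$$

This gives (5.3). ∎

The next lemma says that a small, rapidly oscillating shear makes the effective viscosity as large as we wish. This is why the initial state is forgotten.

**Lemma 5.2.** *For $a\in\mathcal V$ and $\delta>0$, there is $c\in\mathcal V$ with $\|c-a\|_\infty\le\delta$ such that*

$$
\|\nabla e\|^2\le\delta\big(1+\mathcal D(V,e)\big)\tag{5.4}
$$

*for all $e\in W_p$ and all $V\in\mathcal V$ with $\|\nabla(V-c)\|_\infty\le1$.*

*Proof.* For $K>0$, let $\mathcal E=\{x\in\Omega:|DV|\le K\}$. By (5.1) and Hölder's inequality,

$$
\|\nabla e\|^2\le CK^{2-p}\mathcal D+C|\mathcal E|^{1-2/p}\mathcal D^{2/p}.
$$

Fix $K$ with $CK^{2-p}\le\delta/2$. Since $\mathcal D^{2/p}\le1+\mathcal D$, it remains to make $|\mathcal E|$ small.

Take $\chi\in C_c^\infty(\Omega)$ equal to one on an open set $\Omega'$, with $|\Omega\setminus\Omega'|$ small. Set

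$$
c=a+J\nabla\big(k^{-3/2}\chi\sin kx_1\big)\in\mathcal V.
$$

Then $\|c-a\|_\infty\to0$ as $k\to\infty$. On $\Omega'$,

$$
|DV|\ge(k/2)^{1/2}|\sin kx_1|-\|Da\|_\infty-1.
$$

So $|\mathcal E\cap\Omega'|\to0$ as $k\to\infty$, uniformly in $V$. ∎

*Proof of Theorem B.* We may assume $\varepsilon<T$. Let $\delta\in(0,1)$ be small. The constants below may depend on $a,T,M,S,\Omega$, but not on $\delta$ or on the admissible response $y$.

**Step 1: a periodic path.** Take $c$ from Lemma 5.2, and $z\in\mathcal V$ with $\|z-\mathcal N(c)\|\le\delta/2$. Choose $h>0$ so small that

$$
\|z-\mathcal N(c+tz)\|\le\delta,\qquad\|tz\|_{C^1}\le\delta\qquad(0\le t\le h).
$$

A *free phase* is the path $t\mapsto c+tz$, $0\le t\le h$, with $u=0$. A *return phase* is a path from $c+hz$ to $c$ of cost at most $\delta h$. It exists by Theorem 2.2.

Alternate the two phases periodically, in such a way that a free phase ends at time $T$. Let $I_0$ and $I_1$ be the parts of $[0,T]$ occupied by free and return phases. At most $T/h$ return phases meet $[0,T]$, so

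$$
|I_1|+\int_{I_1}\|\nabla V\|_\infty\le\delta T,\qquad\int_0^T\|\mathcal R\|\le2\delta T.\tag{5.5}
$$

Approximate $u$ in $L^1(0,T;L^2(\omega))$ by an element of $C_c^\infty((0,T)\times\omega)$, so that the second bound holds with $3\delta T$. This is our control.

**Step 2: the error inequality.** Let $y$ be an admissible response, $e=y-V$ and $\mathcal D=\mathcal D(V,e)$. On $I_0$, we have $\|V-a\|_\infty\le2\delta$, and (5.4) holds. Hence

$$
|((e\cdot\nabla)V,e)|=|((e\cdot\nabla)e,V)|\le C\delta(1+\mathcal D),\qquad
|\langle f,e\rangle|\le\sqrt\delta\,\big(\|f\|_{-1}^2+1+\mathcal D\big).
$$

On $I_1$, use (5.2) and Young's inequality, with $p'=p/(p-1)<2$:

$$
|((e\cdot\nabla)V,e)|\le\|\nabla V\|_\infty\|e\|^2,\qquad|\langle f,e\rangle|\le\tfrac12\mathcal D+C\|f\|_{-1}^{p'}.
$$

By Hölder's inequality and (5.5), $\int_{I_1}\|f\|_{-1}^{p'}\le C\delta^{1-p'/2}$. At all times, $|(\mathcal R,e)|\le\|\mathcal R\|(1+\|e\|^2)$.

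Put $Y=1+\|e\|^2$. For small $\delta$, (5.3) becomes

$$
Y(t)+\int_s^t\mathcal D\le Y(s)+\int_s^t\sigma Y,
$$

where $\sigma\ge0$ and $\int_0^T\sigma\le\eta:=C(\delta^{1/2}+\delta^{1-p'/2})$. By Gronwall's lemma, for almost every $s$ and every $t\in[s,T]$,

$$
1+\|e(t)\|^2+\int_s^t\mathcal D\le\exp(\eta)\big(1+\|e(s)\|^2\big).\tag{5.6}
$$

**Step 3: a bound independent of $y_0$.** Take $\delta$ so small that $\exp(\eta)\le2$, and put $\Phi(s)=\int_s^T\mathcal D$. By (5.6) and (5.2),

$$
\Phi\le2+C(-\Phi')^{2/p}\quad\text{almost everywhere.}
$$

So $-\Phi'\ge C^{-1}\Phi^{p/2}$ as long as $\Phi\ge4$. Since $\Phi$ is nonincreasing and $p>2$, integration gives

$$
\Phi(s)\le4+Cs^{-2/(p-2)}.\tag{5.7}
$$

**Step 4: conclusion.** Assume $\delta T\le\varepsilon/8$. Then $I_0\cap[\varepsilon/4,\varepsilon/2]$ has measure at least $\varepsilon/8$. By (5.7), it contains a time $s$ at which (5.6) holds and $\mathcal D(s)\le C_\varepsilon$. At that time, (5.4) gives $\|e(s)\|^2\le C_\varepsilon\delta$. By (5.6),

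$$
\|e(t)\|^2\le\exp(\eta)(1+C_\varepsilon\delta)-1\qquad\text{for all }t\in[\varepsilon/2,T].
$$

The right-hand side does not depend on $y$, and it tends to zero with $\delta$.

Let $I=I_0\cap[\varepsilon/2,T]$. Then $T\in I$, $|I|\ge T-\varepsilon$, and $\|V-a\|_\infty\le2\delta$ on $I$. For $\delta$ small enough, every admissible response therefore satisfies $\|y(t)-a\|\le\varepsilon$ on $I$. This proves Theorem B, and with it Theorem A. ∎

## Appendix A. Smooth solenoidal representatives modulo $G$, with polynomial bounds

**Lemma A.1.** *Assume (4.3). Let $R\ge2$ and $B_{5R}\subset\Omega$. There are $k_0=k_0(d,\gamma,R)\ge1$ and $C$ with the following property. Let $L\ge2$, and let $\Psi$ be a vector field supported in $B_R$ with $\|\Psi\|_{C^{0,\gamma}}\le L$. Then some $z\in\mathcal V$ satisfies*

$$
\|z\|_{C^2}\le CL^{k_0},\qquad[z-\Psi]\le C/L.
$$

*Proof.* Mollify $\Psi$ at scale $L^{-2/\gamma}$. The result $\Psi_1$ is supported in $B_{R+1}$ and satisfies

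$$
\|\Psi_1-\Psi\|_\infty\le1/L,\qquad\|\Psi_1\|_{C^3}\le CL_1,\qquad L_1:=L^{1+6/\gamma}.
$$

Let $\Gamma$ be the fundamental solution of $\Delta$, and put $q=\sum_j\partial_j\Gamma*(\Psi_1)_j$. Then $\Delta q=\operatorname{div}\Psi_1$, $\|q\|_{C^3}\le CL_1$, and $q=O(|x|^{1-d})$ at infinity.

For $|x|\ge2R$ we may therefore expand $q=\sum_{k\ge1}q_k$, with $q_k$ harmonic and homogeneous of degree $2-d-k$. On $|x|=2R$, the function $q_k$ is the orthogonal projection of $q$ onto the spherical harmonics of degree $k$. The $C^j$ norm of such a harmonic is at most $C_jk^{d+j}$ times its $L^2$ norm [See]. Hence

$$
|\nabla^jq_k(x)|\le C_jL_1k^{d+j}(2R/|x|)^k,\qquad|x|\ge1.\tag{A.1}
$$

Let $K$ be the least integer with $(3/4)^KL_1\le1/L$. Take smooth cutoffs $\chi_0$ and $\chi_1$ that vanish on $B_1$ and $B_{3R}$, and equal one outside $B_{3/2}$ and $B_{4R}$, respectively. Define

$$
z=\Psi_1-\nabla q+\sum_{k\le K}\operatorname{div}\big(\chi_0\mathbf A(q_k)\big)+\sum_{k>K}\operatorname{div}\big(\chi_1\mathbf A(q_k)\big).
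$$

This field is smooth and divergence-free. By (4.1), it vanishes outside $B_{4R}$. So $z\in\mathcal V$.

By (A.1), the second sum has $C^2$ norm at most $CL_1\sum_{k>K}k^{d+4}(2/3)^k\le C/L$. The first sum has $C^2$ norm at most $CL_1K^{d+5}(2R)^K$. Since $(4/3)^{K-1}\le LL_1$, this is at most $CL^{k_0}$, with $k_0$ depending only on $d,\gamma,R$.

Outside $B_2$, the first sum equals $\nabla\sum_{k\le K}q_k$. Thus (4.3) gives $[z-\Psi]\le C/L$. ∎

## Appendix B. Two lemmas on rotational averages

**Lemma B.1.** *Let $w$ be a continuous vector field, and let $J_0,B$ be skew matrices. With $dQ$ the normalized Haar measure on $O(d)$, put*

$$
W_B(x)=\int_{O(d)}(J_0:QBQ^T)\,Q^Tw(Qx)\,dQ.
$$

*Then $W_B(x)=\mu(|x|)Bx$ for $x\ne0$, where*

$$
\mu(r)=\frac2{(d-1)r^2}\ \operatorname*{mean}_{|x|=r}\ (w\cdot J_0x).
$$

*Proof.* The field $W_B$ is linear in $B$, and $W_{OBO^T}(Ox)=OW_B(x)$ for $O\in O(d)$. Use the basis $B_{ij}=e_j\otimes e_i-e_i\otimes e_j$, $i<j$, and take $x=re_1$.

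The reflection $e_j\mapsto-e_j$ fixes $x$ and changes the sign of $B_{ij}$. So $W_{B_{ij}}(x)$ is parallel to $e_j$. If $i\ge2$, it is also parallel to $e_i$, and hence is zero. Permuting the coordinates $2,\dots,d$ shows that $W_{B_{1j}}(x)=\mu(r)re_j$, with $\mu$ independent of $j$. Thus $W_B(x)=\mu(r)Bx$ at $x=re_1$, and by equivariance on the whole sphere.

To identify $\mu$, sum $W_{B_{ij}}(x)\cdot B_{ij}x$ over $i<j$. Then use $\sum|B_{ij}x|^2=(d-1)|x|^2$, and $\sum(Z:B_{ij})B_{ij}=2Z$ for skew $Z$. ∎

**Lemma B.2.** *Let $m\in L^2(B_3)$. Suppose that $(m,\partial^\alpha(gJ_0x))=0$ for all multi-indices $\alpha$, all radial $g\in C_c^\infty(B_3)$ and all skew $J_0$. Then $\partial_im_j-\partial_jm_i=0$ in $B_3$ for all $i,j$.*

*Proof.* Let $\mathcal K$ be the space of $k\in C^\infty(\mathbb R)$ that vanish on a neighborhood of $[9,\infty)$. For $k\in\mathcal K$, we have $B_{ij}\nabla(k(|x|^2))=2k'(|x|^2)B_{ij}x$. By hypothesis, the distribution $c_{ij}=\partial_im_j-\partial_jm_i$ therefore annihilates every $\partial^\alpha(k(|x|^2))$.

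This derivative equals $(2x)^\alpha k^{(|\alpha|)}(|x|^2)$, plus terms $x^{\alpha'}\tilde k(|x|^2)$ with $|\alpha'|<|\alpha|$ and $\tilde k\in\mathcal K$. Differentiation maps $\mathcal K$ onto itself. By induction on $|\alpha|$, $c_{ij}$ annihilates every $x^\alpha k(|x|^2)$.

So all moments of the compactly supported distribution $k(|x|^2)c_{ij}$ vanish, and it is zero. Since $k\in\mathcal K$ is arbitrary, $c_{ij}=0$ in $B_3$. ∎

## References

[A-F] A. Abbatiello, E. Feireisl, On a class of generalized solutions to equations describing incompressible viscous fluids, *Ann. Mat. Pura Appl.* 199 (2020), 1183–1195.

[A-S] A. Agrachev, A. Sarychev, Navier–Stokes equations: controllability by means of low modes forcing, *J. Math. Fluid Mech.* 7 (2005), 108–152.

[B-L] J. C. Barreira, J. Límaco, Local null controllability of the complete N-dimensional Ladyzhenskaya–Boussinesq model, arXiv:2604.03876.

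[C-L-M-T] P. de Carvalho, J. Límaco, D. Menezes, Y. Thamsten, Local null controllability of a class of non-Newtonian incompressible viscous fluids, arXiv:2307.04064.

[C-L] N. Cîndea, G. Lacour, Null controllability of quasilinear parabolic equations with gradient dependent coefficients, arXiv:2304.08022.

[Co] J.-M. Coron, On the controllability of 2-D incompressible perfect fluids, *J. Math. Pures Appl.* 75 (1996), 155–188.

[C-M-S] J.-M. Coron, F. Marbach, F. Sueur, Small-time global exact controllability of the Navier–Stokes equation with Navier slip-with-friction boundary conditions, *J. Eur. Math. Soc.* 22 (2020), 1625–1673.

[D-R-W] L. Diening, M. Růžička, J. Wolf, Existence of weak solutions for unsteady motions of generalized Newtonian fluids, *Ann. Sc. Norm. Super. Pisa Cl. Sci.* (5) 9 (2010), 1–46.

[F-L-M] E. Fernández-Cara, J. Límaco, S. B. de Menezes, Theoretical and numerical local null controllability of a Ladyzhenskaya–Smagorinsky model of turbulence, *J. Math. Fluid Mech.* 17 (2015), 669–698.

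[G-H-M] N. Glatt-Holtz, D. Herzog, J. Mattingly, Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations, *Ann. PDE* 4 (2018).

[G-T] S. Guerrero, T. Takahashi, Controllability to trajectories of a Ladyzhenskaya model for a viscous incompressible fluid, *C. R. Math.* 359 (2021), 719–732.

[Hel] S. Helgason, *The Radon Transform*, 2nd ed., Birkhäuser, 1999.

[H-L-Z] F. Huang, Z. Liu, Y. Zhuo, Global controllability of the Navier–Stokes equations with no-slip walls, arXiv:2612.21185.

[Lad] O. A. Ladyzhenskaya, New equations for the description of the motions of viscous incompressible fluids, and global solvability for their boundary value problems, *Trudy Mat. Inst. Steklov.* 102 (1967), 85–104.

[L-L-W-Z] J. Liao, Q. Lü, Y. Wang, P. Zhang, Small time global controllability of Navier–Stokes equations, arXiv:2612.24492.

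[Li.1] J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.

[Li.2] J.-L. Lions, On the controllability of distributed systems, *Proc. Natl. Acad. Sci. USA* 94 (1997), 4828–4835.

[N-R] V.-S. Ngo, G. Raugel, Approximate controllability of second grade fluids, arXiv:1910.03092.

[Pi] G. Pisier, Remarques sur un résultat non publié de B. Maurey, *Séminaire d'analyse fonctionnelle* 1980–1981, École Polytechnique, Exp. 5.

[See] R. T. Seeley, Spherical harmonics, *Amer. Math. Monthly* 73 (1966), no. 4, part II, 115–121.

[Sh] A. Shirikyan, Approximate controllability of three-dimensional Navier–Stokes equations, *Comm. Math. Phys.* 266 (2006), 123–151.

[Sm] J. Smagorinsky, General circulation experiments with the primitive equations. I, *Mon. Weather Rev.* 91 (1963), 99–164.
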